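\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\begin{document}

\def\MM{{\mathcal M}}\def\TT{{\mathcal T}}\def\SS{{\mathcal S}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\Stab{{\rm Stab}}\def\Aut{{\rm Aut}}
\def\pp{\bigskip\noindent}

\title{\bf Subgroups of exponential index\\ in the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every constant $C$ and all large $g$, we describe the subgroups of index $\le C^g$ in the mapping class group of a surface of genus $g$ with at most one boundary component. Up to an abelian cover, they come from finite quotients of the fundamental group of the unit tangent bundle. They have finite abelianization and form boundedly many conjugacy classes. We list those of index $<(9^g-1)/2$.
\end{abstract}

\pp
Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary component, and let $\bar\Sigma$ be the closed surface obtained by capping it. We write $\MM(S)$ for the mapping class group of a surface $S$, relative to its boundary, and we set $\MM=\MM(\Sigma)$. The natural map $\MM\to\MM(\bar\Sigma)$ is onto, so the subgroups of $\MM(\bar\Sigma)$ pull back to subgroups of $\MM$ of the same index. Our general reference is \cite{FM}.

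\pp
Paris \cite{Paris} showed that, for $g\ge3$, a proper subgroup of $\MM(\bar\Sigma)$ has index $>4g+4$. The strongest later result that we know is due to Berrick, Gebhardt and Paris \cite{BGP}. They proved that the two smallest indices are $N^\pm_g=2^{g-1}(2^g\pm1)$, that each belongs to a single conjugacy class, and that for $g\ge4$ all other proper subgroups have index at least $5N^-_{g-1}$, which is about $\frac58\,4^g$. Kielak and Pierro \cite{KP} went on to determine the smallest non-trivial quotient. Here we replace $\frac58\,4^g$ by an arbitrary exponential.

\pp
For a connected surface $S$ with boundary, let $\pi(S)$ be the fundamental group of its unit tangent bundle, and let $\zeta\in\pi(S)$ be the class of the fibre. Thus $\pi(S)\simeq\pi_1(S)\times\langle\zeta\rangle$, and $\MM(S)$ acts on $\pi(S)$ fixing $\zeta$. Given an epimorphism $\rho:\pi(\Sigma)\to G$ onto a finite group, we denote by $\MM_\rho$ the stabilizer of $\rho$, and by $\MM_{[\rho]}$ the stabilizer of $\ker\rho$. The index of $\MM_\rho$ in $\MM$ is at most $|G|^{2g}$. The subgroups found in \cite{BGP} are the stabilizers of spin structures, for which $G=\Z/2\Z$ and $\rho(\zeta)\ne0$.

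\pp
{\bf Theorem 1.} {\it For every $C\ge2$ there exists $g_0$ with the following property. If $g\ge g_0$ and $\Gamma$ is a subgroup of $\MM$ of index $\le C^g$, then there is an epimorphism $\rho:\pi(\Sigma)\to G$ such that $|G|^2\le C$ and}
\[
[\MM_\rho,\MM_\rho]\subset\Gamma\subset\MM_{[\rho]}\,.
\]

\pp
{\bf Theorem 2.} {\it For every $C\ge2$ there exists $K$ such that the following hold for all large $g$, both in $\MM(\Sigma)$ and in $\MM(\bar\Sigma)$.
\begin{enumerate}
\item The subgroups of index $\le C^g$ form at most $K$ conjugacy classes.
\item The index of each of them lies between $n^{2g}/K$ and $Kn^{2g}$, for some integer $1\le n\le\sqrt C$.
\item Each of them has finite abelianization.
\end{enumerate}}

\pp
{\bf Corollary 3.} {\it For large $g$, the group $\MM(\Sigma)$ has exactly nine conjugacy classes of proper subgroups of index $<(9^g-1)/2$. Their indices are
\[
dN_g^-\,,\quad dN_g^+\,,\quad d(4^g-1)\,,\qquad d\in\{1,2,4\}\,.
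\]
The same holds for $\MM(\bar\Sigma)$, except that the index $4(4^g-1)$ is missing when $g$ is even. Both groups have a subgroup of index $(9^g-1)/2$.}

\pp
{\bf Remark.} Theorem 2.3 is Ivanov's conjecture \cite{Ivanov} for these subgroups. Earlier cases, such as that of Hain \cite{Hain}, assume that the subgroup contains a given large subgroup, whereas we only bound its index. Our results have two limits. We do not estimate $g_0$, so \cite{BGP} remains the best result in small genus. We also say nothing about arbitrary finite index, where one meets the congruence subgroup problem \cite{Ivanov}.

\pp
The proof of Theorem 1 has three stages. A counting argument first shows that $\Gamma$, after a harmless modification, contains many Dehn twists, and then the framed mapping class group of a large subsurface. Next, pushing a hole of this subsurface around $\Sigma$ produces $\rho$. Finally, we show that the twists obtained in this way account for the commutator subgroup of $\MM_\rho$. As in \cite{Paris}, braid groups play an important part. We also use framings, and we begin by recalling what we need about both.

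\pp
Subsurfaces are compact and connected, with non-empty boundary. Curves are simple and closed, and $\tau_c$ is the Dehn twist along $c$. For $S\subset\Sigma$, the group $\MM(S)$ maps to $\MM$ by extension by the identity, and we omit this map from the notation. We write $S\natural S'$ for two disjoint subsurfaces joined by a band. A {\it block} is a subsurface with connected boundary. It is {\it tethered} if it is joined by an arc to the base point of $\partial\Sigma$. In that case $\Sigma=S\natural S'$ for a complementary block $S'$, and the stabilizer of the tethered embedding of $S$ is $\MM(S')$.

\pp
A {\it framing} of $S$ is a homotopy class of non-vanishing vector fields or, equivalently, a homomorphism $\varphi:\pi(S)\to\Z$ with $\varphi(\zeta)=1$. Its value on the tangent lift of a curve is the winding number. A curve is {\it admissible} if it is non-separating in $S$ and has winding number $0$. We denote by $\MM(S,\varphi)$ the group of classes which preserve the vector field up to homotopy relative to $\partial S$. For a block, this is the stabilizer of the homomorphism $\varphi$. Framings of $S$ and $S'$ determine a unique framing of $S\natural S'$.

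\pp
{\bf Theorem 4} (Calderon, Salter \cite[Theorem B and Sections 2, 5]{CS}). {\it Let $(S,\varphi)$ be a framed surface of genus $\ge5$.
\begin{enumerate}
\item The group $\MM(S,\varphi)$ is generated by the twists along the admissible curves, and it permutes these curves transitively.
\item Suppose that $S$ is a regular neighbourhood of $S_1\cup c$, where $S_1$ has genus $\ge5$ and $c$ is an admissible curve meeting $S_1$ in one essential arc. Then $\MM(S,\varphi)$ is generated by $\MM(S_1,\varphi)$ and $\tau_c$.
\item Suppose that $S$ is a block and is a regular neighbourhood of a family of admissible curves, which pairwise meet at most once and whose intersection graph is a tree containing $E_6$. Then the twists along these curves generate $\MM(S,\varphi)$.
\end{enumerate}}

\pp
We will use the tree with one trivalent vertex and arms of lengths $1$, $2$, $2h-4$, where $h\ge5$. It has a perfect matching, so the corresponding neighbourhood has unimodular intersection form and is a block of genus $h$. There is a unique framing for which its $2h$ curves are admissible. We denote by $(S_0,\varphi_0)$ the framed block obtained for $h=5$.

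\pp
{\bf Lemma 5.} {\it Let $(S,\varphi)$ be a framed block of genus $\ge h+2$. Every framed block of genus $h$ has a tethered embedding in $S$ which respects the framings, and any two such embeddings differ by an element of $\MM(S,\varphi)$.}

\pp
{\bf Proof.} The complementary block has genus $\ge2$. Framings of such a block are classified up to diffeomorphism by the Arf invariant, which takes both values and is additive under $\natural$ (see \cite{RW,Kaw}). \qed

\pp
Take a disc with points $p_1,\dots,p_n$ on its horizontal diameter, and let $W_n$ be the double cover branched over these points. We call it a {\it theta surface}. This model goes back to Birman and Hilden \cite{BH}, and the arcs used below also appear in \cite{HVW}. An arc between two branch points lifts to a curve, and the half twist along the arc lifts to the Dehn twist along the curve. The lowest point of the disc lifts to two {\it ends}. The segment from this point to $p_i$ lifts to an arc $e_i$ joining the ends, which we call a {\it strand}. The surface $W_n$ is a thickening of the union of its strands, and it is a block of genus $(n-1)/2$ when $n$ is odd. We denote by $c_{ij}$ the curve $e_i\cup e_j$.

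\pp
The vertical segment going up from $p_i$ lifts to an arc $\alpha_i$, which crosses $e_i$ once and misses the other strands. For $I\subset\{1,\dots,n\}$, let $W_I$ be $W_n$ cut along the $\alpha_k$ with $k\notin I$. For $i<j$ in $I$, let $c^I_{ij}\subset W_I$ be the lift of the arc from $p_i$ to $p_j$ which passes above the intermediate points indexed by $I$ and below the others. Slide the endpoints of the $\alpha_i$, $i\in I$, along the top of the cut disc to a common position, and call the resulting arcs $\alpha_i^I$. The stabilizer of $\alpha_i^I$ in $\MM(W_I)$ is $\MM(W_{I\setminus\{i\}})$. For $i<j$, the twist along $c^I_{ij}$ or its inverse sends $\alpha_i^I$ to $\alpha_j^I$, and the sign does not depend on $i$ and $j$.

\pp
A {\it twist system} is a pair $(\Delta,\TT)$, where $\Delta$ is a subgroup of $\MM$ and $\TT$ is a $\Delta$-invariant set of non-separating curves whose twists lie in $\Delta$. A framed subsurface $(S,\varphi)$ of genus $\ge5$ is {\it good} if all its admissible curves lie in $\TT$. Then $\MM(S,\varphi)\subset\Delta$, and the subsurfaces of $S$ of genus $\ge5$ are also good. A theta surface is {\it constant} if all its curves $c_{ij}$ lie in $\TT$.

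\pp
{\bf Lemma 6.} {\it Let $(\Delta,\TT)$ be a twist system.
\begin{enumerate}
\item Let $c,t$ meet once, and let $\varepsilon=\pm1$. If two of the curves $c$, $t$, $\tau_c^{\varepsilon}(t)$ lie in $\TT$, then so does the third.
\item If $(S,\varphi)$ is good and $c\in\TT$ meets $S$ in one essential arc, then a regular neighbourhood of $S\cup c$ is good, for the extension of $\varphi$ which makes $c$ admissible.
\end{enumerate}}

\pp
{\bf Proof.} The first part follows from $\tau_c^\varepsilon(t)=\tau_t^{-\varepsilon}(c)$, and the second from Theorem 4. \qed

\pp
{\bf Lemma 7.} {\it Let a group $H$ act transitively on a set $\mathcal A$ and on a finite set $Y$, and let $y\in Y$. The elements $\alpha\in\mathcal A$ such that $|\Stab(\alpha)\,y|\ge|Y|/\lambda$ fall into at most $\lambda$ orbits of $\Stab(y)$.}

\pp
{\bf Proof.} Fix $\alpha_0\in\mathcal A$. The rule $f\alpha_0\mapsto\Stab(\alpha_0)f^{-1}y$ identifies the orbits of $\Stab(y)$ in $\mathcal A$ with those of $\Stab(\alpha_0)$ in $Y$. The orbit attached to $\alpha$ has $|\Stab(\alpha)\,y|$ elements. \qed

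\pp
We now fix $C\ge2$ and a subgroup $\Gamma$ of index $\le C^g$. We set $X=\MM/\Gamma$ and denote by $x\in X$ the coset $\Gamma$. Constants are independent of $g$ and $\Gamma$, and $g$ is always large with respect to them. The commutator in the next proof is modelled on Bochert's argument \cite{Bochert} for producing a $3$-cycle in a large permutation group.

\pp
{\bf Proposition 8.} {\it There is a constant $\delta>0$ with the following property. After replacing $\Gamma$ by a conjugate, there exist disjoint curves $t_0,\dots,t_k$ with connected complement, such that $k\ge\delta g$ and $\tau_{t_0}x=\dots=\tau_{t_k}x$.}

\pp
{\bf Proof.} Let $y\in X$ be uniformly random. For a block $W$ of genus $h$, the mean $E(h)$ of $\log|\MM(W)y|$ depends only on $h$. It is non-decreasing and lies between $0$ and $g\log C$. So we can choose $g/4\le h\le g/2$ such that $E(h)-E(h-1)\le\kappa$, where $\kappa=5\log C$. Take $W=W_n$ with $n=2h+1$. The stabilizer $A_\alpha\subset\MM(W)$ of a non-separating arc $\alpha$ contains the group of a block of genus $h-1$. By Markov's inequality, for all $\lambda>1$,
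\begin{equation}\label{markov}
{\rm Prob}\big(|A_\alpha y|<|\MM(W)y|/\lambda\big)\le\kappa/\log\lambda\,.
\end{equation}

\pp
Say that a curve $c\subset W$ crossing $\alpha$ once is {\it recurrent} for $\alpha$ if $\tau_cu$ fixes $y$ for some $u\in A_\alpha$. All such pairs $(\alpha,c)$ have the same topological type, so this event has a probability $p$ which does not depend on the pair. Let $p'$ be the probability that $\alpha$ has no recurrent curve.

\pp
Set $I=\{1,\dots,n\}$. Reversing the numbering if necessary, we may assume that the positive twist along $c^I_{ij}$ sends $\alpha_i^I$ to $\alpha_j^I$ for $i<j$. If an element of $\MM(W)$ fixes $y$ and sends $\alpha^I_i$ to $\alpha^I_j$, then $c^I_{ij}$ is recurrent for $\alpha^I_i$. Let $m\le n$. By (\ref{markov}) and Lemma 7, the expected number of $i\le m$ for which this happens with some $i<j\le m$ is at least
\[
m-\lambda-m\kappa/\log\lambda\,.
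\]
Taking $m=n$ and $\lambda=\sqrt n$, we see that $p'\to0$ as $g\to\infty$. Taking $\lambda=e^{2\kappa}$ and $m=\lceil4\lambda\rceil$, we see that $p\ge m^{-2}$, which is a positive constant.

\pp
Now take a chain of $4h$ curves in $\Sigma$. Let $W$ and $W'$ be regular neighbourhoods of its first and second halves. They overlap in a square. Removing the square from $W$ amounts to cutting $W$ along a non-separating arc $\alpha$, and we define $\alpha'\subset W'$ in the same way. Then $A_\alpha$ commutes with $\MM(W')$, and $A_{\alpha'}$ commutes with $\MM(W)$. Moreover, a curve of $W$ crossing $\alpha$ once and a curve of $W'$ crossing $\alpha'$ once meet each other once.

\pp
Choose $h$ disjoint curves in $W$, with connected complement, each crossing $\alpha$ once. With probability $\ge p/2$, at least $ph/2$ of them are recurrent for $\alpha$. Since $p'<p/2$, there is a point $y$ for which this holds and for which $\alpha'$ has a recurrent curve $b\subset W'$. Let $c$ be one of the recurrent curves in $W$, and let $\tau_cu$ and $\tau_bu'$ fix $y$, where $u\in A_\alpha$ and $u'\in A_{\alpha'}$. Their commutator is
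\[
\tau_c\tau_b\tau_c^{-1}\tau_b^{-1}=\tau_b^{-1}\tau_c\,.
\]
Hence $\tau_cy=\tau_by$, and this point does not depend on $c$. We replace $\Gamma$ by $\Stab(y)$. \qed

\pp
To a non-separating curve $t$ we attach a twist system. Let $\Delta$ be the group of those $f\in\MM$ for which there is an integer $d(f)$ such that $f\tau_t^jx=\tau_t^{j+d(f)}x$ for all $j$. Modulo the length of the orbit of $x$ under $\tau_t$, the map $d$ is a homomorphism, and its kernel lies in $\Gamma$. Therefore
\begin{equation}\label{comm}
[\Delta,\Delta]\subset\Gamma\,.
\end{equation}
Let $\TT$ be the set of non-separating curves $c$ with $\tau_c\in\Delta$ and $d(\tau_c)=1$. From now on, let $y\in\MM/\Delta$ denote the coset $\Delta$. An element of $\Gamma$ which fixes a curve of $\TT$ fixes all the points $\tau_t^jx$, so it lies in $\Delta$. Thus
\begin{equation}\label{bound}
|\MM(S)\,y|\le C^g\quad\text{if $S$ is disjoint from some curve of $\TT$.}
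\end{equation}
In statements 9, 10, 11, 13 and 14, the system $(\Delta,\TT)$ is the one attached to $t=t_0$. Since the twists of Proposition 8 commute, all the $t_i$ lie in $\TT$.

\pp
{\bf Lemma 9.} {\it Let $\delta>0$ and $\lambda=\lceil C^{2/\delta}\rceil$. Let $W_n\subset\Sigma$ be a theta surface with $n\ge\delta g$, disjoint from some curve of $\TT$. Suppose that there are $s_1,\dots,s_n\in\TT$ with $s_i\cap W_n=\alpha_i$. Then there is a set $I$ of at least $n/2$ indices, divided into at most $\lambda$ classes, such that $c^I_{ij}\in\TT$ whenever $i$ and $j$ are in the same class.}

\pp
{\bf Proof.} Choose $I$ which minimizes $|\MM(W_I)y|\,\lambda^{-|I|}$. Comparing with the full set of indices and using (\ref{bound}), we get $|I|\ge n/2$. Comparing with $I\setminus\{i\}$, we get $|\MM(W_{I\setminus\{i\}})y|\ge|\MM(W_I)y|/\lambda$ for all $i\in I$. By Lemma 7, the arcs $\alpha_i^I$ fall into at most $\lambda$ orbits of $\Delta\cap\MM(W_I)$. Suppose that $\alpha_i^I$ and $\alpha_j^I$ are in the same orbit, and set $c=c^I_{ij}$. Then $\Delta$ contains an element $\tau_c^{\pm1}u$ with $u\in\MM(W_{I\setminus\{i\}})$. As $u$ fixes $s_i$, we have $\tau_c^{\pm1}(s_i)\in\TT$. The curves $c$ and $s_i$ meet once, so $c\in\TT$ by Lemma 6.1. \qed

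\pp
Let $W^1,W^2,W^3$ be disjoint theta blocks. Using two disjoint strips in their complement, join an end of $W^1$ to an end of $W^2$, and the other end of $W^2$ to an end of $W^3$. Choose $m$ strands in each block and connect them by parallel arcs along the strips. Each block reverses the left-to-right order of the strands, and there are three blocks, so we obtain the $m$ strands of a new theta surface. For $m=2$ this surface is an annulus, and we call its core a {\it sum curve}.

\pp
{\bf Lemma 10.} {\it Let $\delta>0$. If $W^1,W^2,W^3$ are constant and each has at least $\delta g$ strands, then every sum curve lies in $\TT$. Moreover, the sum curves are admissible for any framing of the union of the blocks and strips for which the curves $c_{ij}$ of the three blocks are admissible.}

\pp
{\bf Proof.} Any $m$ strands of $W^l$ can be sent, in order, to any other $m$ strands by the lift of a braid, and this lift lies in $\Delta$. So any two of the new theta surfaces with $m$ strands differ by an element of $\Delta$ which matches their strands.

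\pp
Set $n=\lfloor\delta g/2\rfloor-1$. Form a new theta surface with $n$ strands, using the strands $1,3,\dots,2n-1$ of $W^3$. The curves $c_{2i-1,2i}$ of $W^3$, $1\le i\le n$, can serve as the $s_i$ of Lemma 9, and the curve $c_{2n+1,2n+2}$ of $W^3$ is disjoint from the new surface. So Lemma 9 applies, with a constant $\lambda$.

\pp
For a set $J=\{j_0<\dots<j_d\}$ of strands of the new surface, write $c(J)=c^J_{j_0j_d}$. By the first paragraph, whether $c(J)\in\TT$ depends only on $d$. Let $D$ be the set of $d$ for which this holds. Among $\lambda+1$ consecutive elements of the set $I$ given by Lemma 9, two are in the same class. Since $c^I_{ij}=c(I\cap[i,j])$, the set $D$ contains some $d\le\lambda$.

\pp
The curves $c(\{1,\dots,d+1\})$ and $c(\{d+1,\dots,2d+1\})$ lie in $\TT$ and meet once. Twisting one along the other, in the two directions, gives $c(\{1,\dots,2d+1\})$ and $c(\{1,\dots,2d+1\}\setminus\{d+1\})$. Thus $2d$ and $2d-1$ belong to $D$. Now Lemma 6.1 applies to the three curves
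\[
c(\{1,\dots,2d\})\,,\quad c(\{1,\dots,2d+1\})\,,\quad c(\{2d,2d+1\})\,,
\]
and gives $1\in D$. This is the first assertion.

\pp
For the second, take $m=3$ and orient each $c_{ij}$, $i<j$, along $e_i$. The lifted braids preserve the framing, so $c_{12}$, $c_{23}$ and $c_{13}$ have the same winding number. But $c_{13}$ is obtained by twisting $c_{12}$ along $c_{23}$, and its winding number is the sum of the other two. Hence all three vanish. \qed

\pp
{\bf Proposition 11.} {\it There is a constant $\delta>0$ such that $\Sigma$ contains a good block of genus $\ge\delta g$.}

\pp
{\bf Proof.} By change of coordinates, $t_1,\dots,t_k$ are the curves $c_{12},c_{34},\dots,c_{2k-1,2k}$ of a theta block $W_{2k+1}$ disjoint from $t_0$. Apply Lemma 9 to the theta surface spanned by the strands $1,3,\dots,2k-1$, with $s_i=t_i$. One of the classes has at least $k/(2\lambda)$ elements. The arcs $\alpha_i^I$ in this class are the strands of a constant theta surface.

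\pp
Inside that surface, take three disjoint constant theta blocks, each with a number of strands at least proportional to $g$, and join them by two strips. Let $c$ be the sum curve formed with the first two strands of each block. It lies in $\TT$ by Lemma 10. Together with the chains $c_{23},c_{34},\dots$ of the three blocks, it forms a tree with centre $c$ and three arms. Shorten the arms to lengths $1$, $2$, $2h-4$, with $h$ proportional to $g$. By Theorem 4, the regular neighbourhood of the remaining curves is good. \qed

\pp
We turn to the construction of $\rho$. Fix a framed one-holed torus with two curves $a,b$ meeting once, and a side $a^+$ of $a$. We require that $b$ be admissible and that, after cutting along $a$, the framing extend over a disc glued to $a^+$. A {\it probe} in a framed block $(R,\varphi)$ is a tethered embedding of this torus which respects the framings.

\pp
Let $\Sigma=R\natural U$, and choose a probe in $R$. For a subsurface $S$ containing the probe, let $S^*$ be $S$ cut along $a$, and let $\hat S$ be $S^*$ with a disc glued to $a^+$. Pushing this disc defines a homomorphism
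\[
P:\pi(\hat\Sigma)\to\MM(\Sigma^*)\to\MM
\]
(see \cite[Section 4.2]{FM}). Let $q:\pi(\Sigma)\to\pi(U)$ be the retraction which equals $\zeta^\varphi$ on $\pi(R)$. By the choice of $a^+$, it induces a retraction $\pi(\hat\Sigma)\to\pi(U)$, also denoted by $q$. We use the following properties of $P$.
\begin{itemize}
\item[(P1)] The image of the tangent lift of a curve through the disc is $\tau_{c'}\tau_{c''}^{-1}$, where $c'$ and $c''$ run parallel to the curve on the two sides of the disc.
\item[(P2)] If $S\subset R$ contains the probe, and $\ell\in\pi(\hat S)$ satisfies $\varphi(\ell)=0$, then $P(\ell)\in\MM(S^*,\varphi)$.
\item[(P3)] The homomorphism $q\circ P(\gamma)_*$ agrees with $q$ on $\pi(\Sigma^*)$, and sends the tangent lift of $b$ to $q(\gamma)^{\pm1}$.
\end{itemize}
Property (P2) holds because the disc stays aligned with the vector field during the push. Property (P3) holds because $P(\gamma)$ is isotopic to the identity in $\hat\Sigma$, by an isotopy which drags one end of the arc $b\cap\Sigma^*$ along $\gamma$.

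\pp
If $R$ is good, then, by Lemma 5, any two probes in $R$ differ by an element of $\MM(R,\varphi)\subset\Delta$, and this element preserves $q$. So the statements below do not depend on the probe.

\pp
{\bf Lemma 12.} {\it Let $(\Delta,\TT)$ be any twist system, and let $\Sigma=R\natural U$, where $(R,\varphi)$ is good of genus $\ge10$.
\begin{enumerate}
\item If $P(\gamma)(R^*)$, with the transported framing, is good for all $\gamma\in\pi(U)$, then $P(\ker q)\subset\Delta$.
\item Suppose that $P(\ker q)\subset\Delta$. If $\gamma\in\pi(\hat\Sigma)$ and $P(\gamma)(b)\in\TT$, then $P(\gamma)\in\Delta$.
\end{enumerate}}

\pp
{\bf Proof.} The kernel of $q$ is generated by the elements $\gamma\ell\gamma^{-1}$, where $\gamma\in\pi(U)$, $\ell\in\pi(\hat R)$ and $\varphi(\ell)=0$. So Part 1 follows from (P2).

\pp
In Part 2 we may assume that $\gamma\in\pi(U)$. Write $R=R_1\natural H_2$, where $H_2$ is a probe, and choose a probe $H_1$ in $R_1$. We use the indices $1,2$ for the objects attached to these probes. We know that $P_2(\gamma)(b_2)\in\TT$, and we must show that $P_1(\gamma)\in\Delta$.

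\pp
Let $S\subset R$ consist of $R_1$ joined by a band to a collar of the side of $a_2$ opposite to $a_2^+$. We can choose $S$ disjoint from the support of $P_2(\gamma)$, and meeting $b_2$ in one essential arc. Let $S_1\subset R$ be a regular neighbourhood of $S\cup b_2$. Then $P_2(\gamma)(S_1)$ is a regular neighbourhood of $S\cup P_2(\gamma)(b_2)$. By Lemma 6.2, it is good for the transported framing.

\pp
Let $\ell$ be a loop in $S_1$, based at the disc of $H_1$, which goes to $b_2$, follows its tangent lift, and returns by the same path. By (P2), we have $P_1(\ell)\in\MM(S_1,\varphi)$. Therefore
\[
P_1\big(P_2(\gamma)_*\ell\big)=P_2(\gamma)\,P_1(\ell)\,P_2(\gamma)^{-1}\in\Delta\,.
\]
By (P3), the image of $P_2(\gamma)_*\ell$ under $q$ is $\gamma^{\pm1}$. Since $P_1(\ker q)\subset\Delta$, we conclude that $P_1(\gamma)\in\Delta$. \qed

\pp
{\bf Lemma 13.} {\it Let $(R,\varphi)$ be the good block of Proposition 11. Then $P(\ker q)\subset\Delta$.}

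\pp
{\bf Proof.} Let $R_0$ be obtained from $R^*$ by removing a thin neighbourhood of $a^+$ and of an arc joining $a^+$ to the base point. For an arc $\eta$ from $a^+$ to $R_0$ in the complement of $R_0$, let $R_\eta$ be $R_0$ joined along $\eta$ to a collar of $a^+$. We give $R_\eta$ the framing which agrees with $\varphi$ on $R_0$ and on the collar. We have $R^*=R_{\eta_0}$ for a short arc $\eta_0$.

\pp
For $\gamma\in\pi(U)$, the class $P(\gamma)$ is supported outside $R_0$, and it sends $R_{\eta_0}$ to $R_{P(\gamma)\eta_0}$. The group $\pi(U)$ is generated by $\zeta$ and by lifts of simple loops. Each of these generators, and each of their inverses, sends $\eta_0$ to an arc which can be made disjoint from $\eta_0$. So, by Lemma 12.1, it suffices to prove that $R_{\eta'}$ is good whenever $R_\eta$ is good and $\eta'$ is disjoint from $\eta$.

\pp
Choose disjoint blocks $R_1,R_2\subset R_0$ of genus $\ge\delta g/3$. Prolong $\eta$ to $R_1$ and $\eta'$ to $R_2$, keeping them disjoint. Let $Z$ be $R_1$ joined along $\eta$ to the collar of $a^+$. It is good, being a subsurface of $R_\eta$. Let $\psi$ be the framing of $Z\natural R_2$, the sum being taken along $\eta'$.

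\pp
By Lemma 5, there are disjoint theta blocks $W^1,W^2\subset R_1$ and $W^3\subset R_2$, each with at least $\delta g/4$ strands, whose curves $c_{ij}$ are admissible. In particular they are constant. Join $W^1$ to $W^2$ inside $Z$, and join $W^2$ to $W^3$ by a strip which leaves $Z$ along $\eta'$. By Lemma 10, a sum curve $c$ lies in $\TT$ and is admissible for $\psi$. It meets $Z$ in one essential arc, so a regular neighbourhood of $Z\cup c$ is good for $\psi$.

\pp
This neighbourhood is $Z$ joined along $\eta'$ to a collar of an admissible curve $c_0\subset R_2$. It therefore contains the band sum $c_1$ of $c_0$ and $a^+$ along $\eta'$. The framing extends over a disc glued to $a^+$, so $c_1$ is admissible, and $c_1\in\TT$. Finally, $c_1$ meets $R_0$ in one essential arc, and $R_{\eta'}$ is a regular neighbourhood of $R_0\cup c_1$. By Lemma 6.2, it is good. \qed

\pp
Let $\rho:\pi(\Sigma)\to G$ be a homomorphism, and set $z=\rho(\zeta)$. A framed subsurface $(S,\varphi)$ is {\it flat} if $\rho=z^\varphi$ on $\pi(S)$. If a probe lies in a flat block, then $\rho$ factors through $q$, and so it induces a homomorphism on $\pi(\hat\Sigma)$. We write $P(\ker\rho)$ for the image of the kernel of this homomorphism.

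\pp
{\bf Proposition 14.} {\it There is an epimorphism $\rho:\pi(\Sigma)\to G$, with $|G|$ bounded by a constant, such that the block $(R,\varphi)$ of Proposition 11 is flat and $P(\ker\rho)\subset\Delta$.}

\pp
{\bf Proof.} Write $\Sigma=R\natural U$, and let $L=\{\gamma\in\pi(U);\,P(\gamma)\in\Delta\}$. This subgroup does not depend on the probe, and $P^{-1}(\Delta)=q^{-1}(L)$ by Lemma 13. It suffices to bound the index of $L$, for then we can take $\rho$ to be $q$ followed by the action on $\pi(U)/L$.

\pp
By Lemma 5, we can write $R=R_1\natural H_k\natural\cdots\natural H_1$, where the $H_j$ are probes and $R_1$ has genus $3$. Set $U_j=H_j\natural\cdots\natural H_1\natural U$ and $U_0=U$. The block $R_1$ contains a curve of $\TT$. So, by (\ref{bound}), there is some $j$ such that
\[
|\MM(U_j)y|\le C^{g/k}\,|\MM(U_{j-1})y|\,.
\]
Set $A=\MM(U_{j-1})$ and $B=P_j(\pi(U_{j-1}))$. Then $A$ normalizes $B$ and fixes $b_j$, and $BA\subset\MM(U_j)$. Suppose that $vu\in\Delta$, with $v\in B$ and $u\in A$. Then $v(b_j)=vu(b_j)\in\TT$, so $v\in\Delta$ by Lemma 12.2, and hence $u\in\Delta$. It follows that $|BAy|=|By|\,|Ay|$. Thus
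\[
[\pi(U):L]=|By|\le C^{g/k}\,,
\]
and this is bounded because $k\ge\delta g-3$. \qed

\pp
In the next four statements, $\rho:\pi(\Sigma)\to G$ is any epimorphism onto a finite group, $z=\rho(\zeta)$, and $g$ is large with respect to $|G|$. The first of them is a variant, for unit tangent bundles, of arguments of Dunfield and Thurston \cite[Section 6]{DT}. See also \cite{Putman2}.

\pp
{\bf Lemma 15.} {\it Let $B$ be a tethered block.
\begin{enumerate}
\item If $B$ has genus $\ge h+|G|$, then it contains a flat block of genus $h$.
\item Suppose that $B$ has genus $\ge h+|G|+4$ and that $\rho(\pi(B))=G$. Let $\sigma:\pi(B_0)\to G$ be a homomorphism with $\sigma(\zeta)=z$, where $B_0$ is a block of genus $h$. Then $B=B_1\natural B_2$, where the restriction of $\rho$ to $B_1$ is isomorphic to $\sigma$, and $\rho(\pi(B_2))=G$.
\end{enumerate}
In particular, the index of $\MM_\rho$ is at least $|G|^{2(g-|G|-4)}$.}

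\pp
{\bf Proof.} A block of genus $\ge|G|$ is a theta surface with more than $2|G|$ strands. Three of these strands have the same value in $G/\langle z\rangle$, and they span a one-holed torus on which $\rho$ takes values in $\langle z\rangle$. Remove this torus and repeat, $h$ times in all. On the sum $S$ of these tori, $\rho$ takes values in $\langle z\rangle$. Since $\pi_1(S)$ is free, $\rho=z^\varphi$ on $S$ for some framing $\varphi$. This proves Part 1.

\pp
For Part 2, by induction, it suffices to treat $h=1$. By Part 1 and Lemma 5, we have $B=H_1\natural H_2\natural B_3$, where $H_1,H_2$ are flat probes. Then $\rho(\pi(B_3))=G$. By (P3), pushing the two discs around $B_3$ gives arbitrary values to $b_1$ and $b_2$, without changing $\rho$ on $a_1$, $a_2$ or $B_3$. There is a tethered one-holed torus $J\subset H_1\natural H_2$ whose fundamental group maps isomorphically onto the free group $\pi_1(H_1\natural H_2)/\langle\!\langle a_1,a_2\rangle\!\rangle$. Indeed, $J\times[0,1]$ is a handlebody of genus $2$, and we may take $a_1,a_2$ to be a system of meridians. So suitable values of $b_1,b_2$ give any prescribed restriction to $J$, and the complement of $J$ contains $B_3$.

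\pp
The last assertion is Part 2 with $B=\Sigma$, since there are $|G|^{2h}$ choices for $\sigma$. \qed

\pp
Let $\SS_\rho$ be the set of flat tethered embeddings of $(S_0,\varphi_0)$ in $\Sigma$. Let $\TT_\rho$ be the set of images of the admissible curves of $S_0$ under these embeddings, and let $\Lambda_\rho$ be the group generated by the twists along the curves of $\TT_\rho$. This is a normal subgroup of $\MM_\rho$, and $(\Lambda_\rho,\TT_\rho)$ is a twist system. By Lemma 5 and Theorem 4.1, every flat subsurface of genus $\ge7$ is good for this system.

\pp
{\bf Proposition 16.} {\it
\begin{enumerate}
\item The group $\Lambda_\rho$ acts transitively on $\SS_\rho$ and on $\TT_\rho$.
\item Let $(\Delta,\TT)$ be any twist system. Suppose that some flat block $R$ of genus $\ge7$ is good, and that $P(\ker\rho)\subset\Delta$ for a probe in $R$. Then $\TT_\rho\subset\TT$, and hence $\Lambda_\rho\subset\Delta$.
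\end{enumerate}}

\pp
{\bf Proof.} Call two tethered blocks adjacent if they meet only at the base point. We first show, by the method of \cite{Putman1}, that the resulting graph on $\SS_\rho$ is connected. Set $m=|G|+7$, and assume that $g\ge2m+1$. The graph of tethered blocks of genus $m$ is connected. Indeed, $\MM$ is transitive on its vertices and is generated by the groups of the first $m+1$ handles and of the last $g-m$ handles. These two groups fix, respectively, the adjacent blocks formed by the last $m$ and the first $m$ handles. Every block of genus $m$ contains a member of $\SS_\rho$, by Lemmas 15.1 and 5, and every member lies in such a block. Members lying in adjacent blocks are adjacent. So the graph on $\SS_\rho$ is connected.

\pp
Let $S,S'\in\SS_\rho$ be adjacent, and let $\psi$ be the resulting flat framing of $S\natural S'$. By Lemma 5, an element of $\MM(S\natural S',\psi)\subset\Lambda_\rho$ sends $S$ to $S'$. Together with Theorem 4.1, this proves Part 1.

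\pp
For Part 2, fix a probe in $S_0$. Consider the following property of a member $S\in\SS_\rho$: it is good for $(\Delta,\TT)$, and $P(\ker\rho)\subset\Delta$ for its probe. This property is invariant under $\Delta\cap\MM_\rho$, and it holds for a member lying in $R$. We show that it passes from $S$ to an adjacent member $S'$. By the previous paragraph, it suffices to check that $(S\natural S',\psi)$ is good.

\pp
Let $c$ be an admissible curve of $S'$. Let $c'$ be its band sum with $a^+$ along an arc which misses $b$ and passes once from $S$ to $S'$. The tangent lift of $c$ lies in $\ker\rho$, so $\tau_{c'}\tau_c^{-1}\in\Delta$ by (P1). Thus $\tau_{c'}(b)\in\TT$, and $c'\in\TT$ by Lemma 6.1. The curve $c'$ is admissible for $\psi$ and meets $S$ in one essential arc. By Lemma 6.2, the sum of $S$ and a collar of $c$ is good. In particular $c\in\TT$. Now take for $c$ one of the ten curves defining $S'$, and add the other nine one at a time, following the tree. Repeated use of Lemma 6.2 shows that $S\natural S'$ is good. \qed

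\pp
{\bf Proposition 17.} {\it
\begin{enumerate}
\item For a probe in a flat block of genus $\ge10$, we have $P(\ker\rho)\subset\Lambda_\rho$.
\item We have $[\MM_\rho,\MM_\rho]=[\Lambda_\rho,\Lambda_\rho]$.
\end{enumerate}}

\pp
{\bf Proof.} Let $R$ be the flat block of Part 1. By (P3), every $P(\gamma)(R^*)$ is flat, hence good for $(\Lambda_\rho,\TT_\rho)$. So $P(\ker q)\subset\Lambda_\rho$ by Lemma 12.1. If $\rho(\gamma)=1$, then $P(\gamma)\in\MM_\rho$ by (P3), so $P(\gamma)(b)\in\TT_\rho$. Lemma 12.2 now gives Part 1.

\pp
Say that a block $U$ {\it carries} $\rho$ if $\MM_\rho=\Lambda_\rho\cdot(\MM_\rho\cap\MM(U))$. Set $Q=\MM_\rho/[\Lambda_\rho,\Lambda_\rho]$. By Proposition 16.1, all the twists along $\TT_\rho$ have the same image in $Q$. Since $\MM_\rho$ permutes these twists, the image of $\Lambda_\rho$ is central in $Q$. Suppose that two disjoint blocks carry $\rho$. Then $Q$ is generated by its centre together with either of two commuting subgroups, so it is abelian. We look for two such blocks, and we are free to change $\rho$ within its $\MM$-orbit.

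\pp
By Proposition 16.1, the complement of a member of $\SS_\rho$ carries $\rho$. Repeating this inside the complement, we obtain $\Sigma=R\natural U$, where $R$ is flat, $U$ carries $\rho$, and the genus of $U$ is bounded in terms of $|G|$. Note that $\rho(\pi(U))=G$.

\pp
Take a probe in $R$ and $\gamma\in\pi(U)$. For $f\in\MM_\rho\cap\MM(U)$, Part 1 gives
\[
P(\gamma)^{-1}f\,P(\gamma)\,f^{-1}=P(\gamma^{-1}f_*\gamma)\in\Lambda_\rho\,.
\]
So $P(\gamma)^{-1}(U)$ carries $\rho$. Equivalently, $U$ carries $\rho\circ P(\gamma)_*^{-1}$. This homomorphism agrees with $\rho$ outside the probe and sends $b$ to $\rho(\gamma)^{\mp1}$. Doing this successively with $|G|$ disjoint probes, we may assume that $U$ carries $\rho$ and that $\rho(\pi(R))=G$.

\pp
By Lemma 15.2, the block $R$ contains two disjoint tethered copies of $(U,\rho|_U)$. The braid group on three strands acts by permuting $U$ and these two copies. With suitable orientation conventions, the generator $\beta_i$ changes the restrictions $(\sigma,\sigma')$ of $\rho$ to the blocks in positions $i,i+1$ into $(w\sigma'w^{-1},\sigma)$, where $w$ is the value of $\sigma$ on the boundary loop. Here $w$ is the same for the three blocks, and conjugation by $w$ does not change it. Record each restriction by the power of $w$ by which it has been conjugated. Applying $\beta_2^{-1},\beta_1,\beta_2,\beta_1^{-1}$ in turn gives
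\[
(0,0,0)\mapsto(0,0,-1)\mapsto(1,0,-1)\mapsto(1,0,0)\mapsto(0,0,0)\,.
\]
So this braid lies in $\MM_\rho$. It permutes the three blocks cyclically, and hence it sends $U$ to a disjoint block which also carries $\rho$. \qed

\pp
{\bf Proposition 18.} {\it The order of $H_1(\MM_\rho)$ is bounded in terms of $|G|$.}

\pp
{\bf Proof.} Call a {\it standard handle} a flat one-holed torus with two curves of winding number $\pm1$ meeting once. By Lemmas 15.1 and 5, the pair $(\Sigma,\rho)$ is obtained from an epimorphism on a block of genus $|G|+2$ by adding standard handles. There are finitely many such epimorphisms. Fix one, and let $\rho_k$ be the result of adding $k$ standard handles.

\pp
For large $k$, the map $H_1(\MM_{\rho_k})\to H_1(\MM_{\rho_{k+1}})$ is onto. Indeed, by Lemma 5, some member of $\SS_{\rho_{k+1}}$ contains the last handle. Its complement carries $\rho_{k+1}$, and the image of $\Lambda_{\rho_{k+1}}$ in homology is generated by any one of the defining twists. Since the groups $H_1(\MM_{\rho_k})$ are finitely generated, they are eventually isomorphic to their direct limit. It remains to see that this limit has rank $0$.

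\pp
We use a theorem of Galatius and Randal-Williams \cite[Theorem 1.5]{GRW}, in dimension $2$. Let $\theta:B\to BO(2)$ be a tangential structure with $B$ connected. Consider the moduli space of $\theta$-surfaces with a fixed non-empty boundary whose map to $B$ is onto on $\pi_1$. Stabilize it by adding handles whose structure extends to the plane along two dual curves. The theorem says that, if this moduli space is non-empty, then the limit has the homology of $\Omega^\infty MT\theta$.

\pp
Let $r$ be the order of $z$, and let $\tilde G$ be the quotient of $G\times S^1$ by the subgroup generated by $(z,e^{-2\pi i/r})$. The map $(u,w)\mapsto w^r$ induces $\tilde G\to SO(2)$, with kernel $G$. We take $B=B\tilde G$. A $\theta$-structure is then a $G$-cover of the unit tangent bundle with monodromy $z$ along the fibre. The space of such structures relative to the boundary has contractible components. So the component of the moduli space determined by $\rho_k$ is a classifying space for $\MM_{\rho_k}$, and the stabilization is by standard handles. By the Thom isomorphism,
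\[
\varinjlim H_1(\MM_{\rho_k};\Q)\simeq\pi_1(MT\theta)\otimes\Q\simeq H_3(B\tilde G;\Q)=0\,,
\]
because $B\tilde G$ has the rational homology of $BSO(2)$. \qed

\pp
{\bf Proof of Theorem 1.} The statement is invariant under conjugation of $\Gamma$. By Propositions 14 and 16.2, there is an epimorphism $\rho$ onto a group of bounded order such that $\Lambda_\rho\subset\Delta$. By Proposition 17.2 and (\ref{comm}), we get $[\MM_\rho,\MM_\rho]\subset\Gamma$. Among all the epimorphisms satisfying this last inclusion, choose $\rho$ with $|G|$ minimal.

\pp
Let $f\in\Gamma$. Set $\rho_1=\rho$ and $\rho_2=\rho\circ f_*$, and let $\rho_3$ be the quotient map by $\ker\rho_1\cdot\ker\rho_2$. For $i=1,2$, we have $[\Lambda_{\rho_i},\Lambda_{\rho_i}]\subset\Gamma$. Lemma 15.1, applied to the pair $(\rho_1,\rho_2)$, gives a framed block $R$ of genus $10$ which is flat for $\rho_1$, $\rho_2$ and $\rho_3$. Choose an admissible curve $t\subset R$, and let $(\Delta,\TT)$ now be the twist system attached to $t$.

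\pp
For $i=1,2$, the group $\Lambda_{\rho_i}$ is generated by $\tau_t$ and by its commutator subgroup. The latter is normalized by $\tau_t$ and fixes $x$, so it fixes every $\tau_t^jx$. Thus $\Lambda_{\rho_i}\subset\Delta$ and $\TT_{\rho_i}\subset\TT$, and $R$ is good. By Proposition 17.1, the group $\Delta$ contains $P(\ker\rho_1)$ and $P(\ker\rho_2)$. All three homomorphisms factor through $q$, so these two groups generate $P(\ker\rho_3)$. Propositions 16.2 and 17.2, with (\ref{comm}), give $[\MM_{\rho_3},\MM_{\rho_3}]\subset\Gamma$. By minimality, $\ker\rho_1=\ker\rho_3=\ker\rho_2$. This proves that $\Gamma\subset\MM_{[\rho]}$.

\pp
Finally, $\MM_{[\rho]}/\MM_\rho$ embeds in $\Aut(G)$. So Lemma 15 yields
\[
C^g\ge[\MM:\MM_{[\rho]}]\ge|G|^{2(g-|G|-4)}/|\Aut(G)|\,.
\]
As $|G|$ is bounded, this forces $|G|^2\le C$ for large $g$. \qed

\pp
{\bf Proof of Theorem 2.} It suffices to treat $\MM$. Let $\rho$ be given by Theorem 1. By Proposition 18, the group $\MM_{[\rho]}/[\MM_\rho,\MM_\rho]$ has bounded order. The proof of that proposition also shows that the possible $\rho$ form boundedly many $\MM$-orbits. This gives Part 1. The index of $\MM_\rho$ lies between $|G|^{2(g-|G|-4)}$ and $|G|^{2g}$, which gives Part 2 with $n=|G|$.

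\pp
For Part 3, let $K$ be the constant of Part 2 for $2C$, and fix an integer $m>K^2$. Let $n$ be the integer attached to $\Gamma$. If $\Gamma$ maps onto $\Z$, then $\MM$ has a subgroup of index $m[\MM:\Gamma]\le(2C)^g$. For large $g$, this index is greater than $Kn^{2g}$ and smaller than $(n+1)^{2g}/K$, which contradicts Part 2. Since $\Gamma$ is finitely generated, its abelianization is finite. \qed

\pp
{\bf Proof of Corollary 3.} The stabilizer of a line in $H^1(\bar\Sigma;\Z/3\Z)$ has index $(9^g-1)/2$. Let $\Gamma\subset\MM$ have smaller index. In the closed case, $\Gamma$ is the preimage of the given subgroup. Theorem 1, with $C=9$, gives $\rho$ with $|G|\le3$.

\pp
{\bf Case 1:} $|G|=1$. The group $\MM$ is perfect (see \cite{FM}), so $\Gamma=\MM$.

\pp
{\bf Case 2:} $|G|=3$. If $z=1$, then $\ker\rho$ corresponds to a line in $H^1(\Sigma;\Z/3\Z)$, and its orbit has $(9^g-1)/2$ elements. If $z\ne1$, then $\ker\rho$ corresponds to a $3$-spin structure, and the $9^g$ such structures form one orbit \cite{RW}. Either way, the index of $\MM_{[\rho]}$ is too large.

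\pp
{\bf Case 3:} $|G|=2$. Here $\MM_{[\rho]}=\MM_\rho$, so $\Gamma$ corresponds to a subgroup of $H_1(\MM_\rho)$. The homomorphism $\rho$ is an odd spin structure, an even spin structure, or a non-zero class in $H^1(\Sigma;\Z/2\Z)$. These form three orbits, of sizes $N_g^-$, $N_g^+$ and $4^g-1$, and they all extend to $\bar\Sigma$. For large $g$, the abelianization of the stabilizer of a spin structure is $\Z/4\Z$, on both $\Sigma$ and $\bar\Sigma$ (Harer \cite{Harer}; see also \cite{RW}). By Sato \cite{Sato}, for $g\ge4$, the abelianization of the stabilizer of a non-zero class is $\Z/4\Z$ on $\Sigma$, and on $\bar\Sigma$ it is $\Z/4\Z$ for odd $g$ and $\Z/2\Z$ for even $g$. The subgroups of these cyclic groups give exactly the listed indices, and these indices are pairwise distinct. \qed

\end{document}
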